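\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\oo}{\mathcal O}
\newcommand{\bb}{\mathcal B}
\newcommand{\pb}{\overline{P}_n}
\newcommand{\g}{\Gamma}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ep}{\epsilon}
\newcommand{\defn}{\medskip\noindent{\bf Definition. }}

\title[Minimal generation of $p$-adic semialgebraic sets]{Minimal generation of semialgebraic sets over $p$-adically closed fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the $p$-adic analogue of the Br\"ocker--Scheiderer theorem, with optimal bounds. We also show that every semialgebraic subset of $\Q_p^d$ can be described by $\binom d2+2$ polynomials, and that this number cannot be lowered.
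\end{abstract}

\maketitle

\section*{Introduction}

Let $K$ be a $p$-adically closed field; for instance, a finite extension of $\Q_p$. For an integer $n\ge2$, denote
\[
P_n=\{a^n\mid a\in K^*\},\qquad \pb=P_n\cup\{0\}.
\]
By a theorem of Macintyre \cite{Mac}, the conditions $f\in P_n$ play over $K$ the role that the inequalities $f>0$ play over a real closed field.

Let $V$ be an affine variety over $K$. A subset of $V(K)$ is {\bf basic open}, respectively {\bf basic closed}, of exponent $n$ if it has the form
\[
\{f_1,\dots,f_m\in P_n\},\qquad\mbox{respectively}\qquad \{f_1,\dots,f_m\in\pb\},
\]
for some $f_1,\dots,f_m\in K[V]$. A family $g_1,\dots,g_s\in K[V]$ is {\bf separating} for $S\subseteq V(K)$ if, for some exponent $N$, the set $S$ is a Boolean combination of sets $\{cg_i\in P_N\}$ with $c\in K^*$. The {\bf semialgebraic} sets are those admitting a separating family.

Over a real closed field, the number of polynomials needed to describe such sets is bounded in terms of $d=\dim V$ alone. By the theorem of Br\"ocker and Scheiderer \cite{Br84,Br91,Sch}, a basic open set can be written with $d$ inequalities and a basic closed set with $d(d+1)/2$ inequalities, and both numbers are optimal. Separating families have bounded size too \cite{Mar}. Accounts of this theory can be found in \cite{ABR} and \cite[Section 6.5]{BCR}.

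Much of real semialgebraic geometry has a $p$-adic counterpart. This includes the real spectrum \cite{Rob,BS}, cell decomposition \cite{De}, dimension theory \cite{SvdD}, classification up to semialgebraic bijection \cite{Cl} and triangulation \cite{Da}; see the survey \cite{Be}. The problem of minimal generation seems to have remained open: we know of no bound depending only on the dimension for any of the three kinds of $p$-adic sets above.\footnote{We have not been able to consult the notes \cite{BS}.} The real proofs rely on Pfister forms, and every quadratic form in five or more variables over $K$ is isotropic.

In this paper we solve the problem for all $K$, all $n\ge 2$ and all $d\ge1$. The number of polynomials needed in the worst case is exactly the following.
\[
\renewcommand\arraystretch{1.4}
\begin{array}{l|c|c}
&\ \mbox{in }K^d\ &\ \mbox{in varieties of dimension }d\\ \hline
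\mbox{basic open sets}&d&d\\
\mbox{basic closed sets}&\binom{d+1}2&\binom{d+1}2\\
\mbox{semialgebraic sets}\ &\ \binom d2+2\ &\binom{d+1}2+1
\end{array}
\]
In the first two rows the exponent $n$ is preserved, and the values agree with the real ones. In the last row the exponent may depend on the set. This row differs sharply from the real case, where the number grows exponentially with $d$.

The main tool is a sorting procedure. Given functions $f_1,\dots,f_m$, we order a finite set of monomials in the $f_i$ according to their valuations, and we extract a basis by the greedy algorithm. The basis changes from point to point, but its power classes are those of a single tuple of regular functions. If $m>d$, an algebraic relation between the $f_i$ forces the first of these functions to have bounded valuation. A second relation allows us to absorb this function into the other ones.

Section \ref{secBack} collects the facts on $p$-adically closed fields that we need. Section \ref{secSort} develops the sorting procedure. In Section \ref{secBasic} we obtain the first two rows of the table (Theorems \ref{open}, \ref{closed} and \ref{sharpBasic}), and in Section \ref{secSep} the third one (Theorems \ref{sep} and \ref{sharpSep}). In Section \ref{secReal} we return to real closed fields, explain the discrepancy in the third row, and treat semialgebraic sets with a fixed exponent.

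\section{Background on $p$-adically closed fields}\label{secBack}

\subsection{Power classes}
A $p$-adically closed field is a henselian valued field $(K,v)$ of characteristic zero with the following properties. The residue field is finite of characteristic $p$, the value group $\g$ has a least positive element $1=v(\pi)$, the quotient $\g/\Z$ is divisible, and $v(p)\in\Z$. Let $\oo$ be the valuation ring. We use the following standard facts \cite{Mac,PR}.

\begin{enumerate}
\item[(F1)] For every $N$, the group $K^*/P_N$ is finite and $P_N$ contains $1+\pi^r\oo$ for some positive integer $r$. Also, $-1\notin P_N$ for some $N$.
\item[(F2)] The image of a semialgebraic set under a polynomial map is semialgebraic.
\item[(F3)] If $K'$ is a $p$-adically closed valued extension of $K$, with the same residue field and the same least positive value, then $K'$ is an elementary extension of $K$.
\end{enumerate}

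The {\bf class} of $a\in K$ modulo $P_N$ is $[a]_N=aP_N$. Note that $0$ is alone in its class. Thus, $g_1,\dots,g_s$ is separating for $S$ with exponent $N$ if and only if $S$ is a union of fibres of the map
\[
x\longmapsto\left([g_1(x)]_N,\dots,[g_s(x)]_N\right).
\]
This property is preserved if we replace $N$ with a multiple.

From now on, we fix $n\ge2$ and write $[a]=[a]_n$. We also fix a positive multiple $\rho$ of $n$ such that $1+\pi^\rho\oo\subseteq P_n$. Then,
\begin{equation}\label{negl}
v(b)\ge v(a)+\rho\ \Longrightarrow\ [a+b]=[a].
\end{equation}
The binary form $\langle a,b\rangle=a^{2\rho+1}+\pi^\rho b^{2\rho+1}$ therefore satisfies
\begin{equation}\label{select}
[\langle a,b\rangle]=\begin{cases}[a],&\mbox{if }v(a)\le v(b),\\ [b],&\mbox{if }v(a)>v(b).\end{cases}
\end{equation}
In particular, $\langle a,b\rangle=0$ if and only if $a=b=0$.

\subsection{Regular functions and step functions}
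By a {\bf variety} we mean a reduced affine $K$-scheme of finite type. By iterating the form $\langle\,,\rangle$, we see that the $K$-points of a closed subvariety are the zeros of a single polynomial.

Let $V$ be a variety of dimension at most $d$, and $T\subseteq V(K)$ a subset. Let $A=A(T)$ be the ring of functions $T\to K$ of the form $a/b$, where $a,b\in K[V]$ and $b$ has no zeros in $T$. The units of $A$ are the functions without zeros. Any $d+1$ elements of $A$ satisfy a nonzero polynomial relation over $K$: take a relation on each irreducible component of $V$ that meets $T$, and multiply them.

We can always return from regular functions to polynomials. If $T=\{h\ne0\}$ for some $h\in K[V]$, and $g=a/b\in A$, then
\begin{equation}\label{clear}
\tilde g=ab^{N-1}h^N\in K[V]
\end{equation}
vanishes on $V(K)\setminus T$ and satisfies $[\tilde g]_N=[g]_N$ on $T$.

\defn A subset of $T$ is {\bf simple} if it is a finite Boolean combination of sets $\{v(a)\ge0\}$ with $a\in A$. A {\bf step function} is a map from $T$ to a finite set whose fibres are simple.

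\begin{lemma}\label{step}
\begin{enumerate}
\item[(a)] For every simple set $E$ and every integer $s\ge1$, there exists $e\in A$ such that $v(e)\ge s$ on $E$ and $v(1-e)\ge s$ on $T\setminus E$.
\item[(b)] Every step function $T\to K^*/P_N$ is equal to $[u]_N$ for some $u\in A^*$.
\item[(c)] If $u\in A^*$ and $v(u)$ takes finitely many values, then $[u]$ is a step function.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Suppose first that $s=1$. For $E=\{v(a)\ge0\}$, take $e=\pi a^2/(1+\pi a^2)$; note that $v(\pi a^2)$ is never zero. Complements and unions are obtained by taking $1-e$ and products. For an arbitrary $s$, replace $e$ with $e^s/(e^s+(1-e)^s)$.

(b) Let $E_j$ be the fibre over $[c_j]_N$, where the representatives satisfy $0\le v(c_j)<N$. Take $r$ as in (F1), and let $e_j$ be given by (a) for $E_j$ and $s=N+r$. The function $u=\sum_jc_j(1-e_j)$ takes values in $c_j(1+\pi^r\oo)$ on $E_j$.

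(c) Since $\oo/\pi^\rho\oo$ is finite, the values of $u$ lie in finitely many balls $c(1+\pi^\rho\oo)$. The preimage of such a ball is the simple set $\{v((u-c)/(c\pi^\rho))\ge0\}$, and $[u]$ is constant on it.
\end{proof}

The next observation takes care of reducible varieties.

\begin{lemma}\label{generic}
For every $f\in K[V]$ there exists $f'\in K[V]$, not identically zero on any irreducible component of $V$, such that at each $x\in V(K)$ either $f'(x)=f(x)$, or else $f(x)=0$ and $f'(x)\in P_n$.
\end{lemma}

\begin{proof}
For each component on which $f$ vanishes, choose a polynomial which is nonzero on it and vanishes on all other components. Let $b$ be the sum of these polynomials. Then $fb=0$, and we may take $f'=f+b^n$.
\end{proof}

\subsection{Patching}
The following result replaces the H\"ormander--\L ojasiewicz inequality used in the real case. Inequalities of this type are well known over $\Q_p$ (see \cite{DvdD}). We include a proof which is valid for every $K$.

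\begin{lemma}\label{patch}
Let $X\subseteq V(K)$ be defined by a finite conjunction of conditions of the form $f\in\pb$ or $f\notin P_n$, with $f\in K[V]$. Let $a,b\in K[V]$, and suppose that every zero of $a$ in $X$ is a zero of $b$. Then, there exists $g\in K[V]$ such that
\begin{enumerate}
\item[(a)] $[g]=[a]$ on $X$.
\item[(b)] At each point of $V(K)$ we have $[g]\in\{[a],[b]\}$, and $g=0$ only if $a=b=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $x_1,\dots,x_r$ generate $K[V]$, and take $\omega=\prod_i(1+\pi x_i^2)$. On $V(K)$ we have $v(\omega)\le\min\{0,v(x_1),\dots,v(x_r)\}$.\medskip

\noindent{\bf Claim.} There exist $\gamma\in\g$ and a positive integer $L$ such that
\[
v(a)\le\gamma+L\left(|v(b)|+|v(\omega)|\right)\quad\mbox{ on }X\cap\{b\ne0\}.
\]

Suppose not. By compactness, there are an elementary extension $K_1$ of $K$ and a point $x\in X(K_1)$ with $b(x)\ne0$ and $v(a(x))>\Delta$, where $\Delta$ is the smallest convex subgroup containing $\g$, $v(b(x))$ and $v(\omega(x))$. The coarsening $v_\Delta$ of $v$ determined by $\Delta$ is henselian, and trivial on $K$. Its residue field $K'$ carries a henselian valuation with value group $\Delta$ and with the same residue field as $K$. By (F3), $K'$ is an elementary extension of $K$.

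The coordinates of $x$ are $v_\Delta$-integral, so that $x$ reduces to a point $y\in V(K')$, and $a(y)=0\ne b(y)$. Take $f\in K[V]$. If $f(x)$ is an $n$-th power, then so is $f(y)$. If $f(y)$ is a nonzero $n$-th power, then so is $f(x)$, by Hensel's lemma for $v_\Delta$. Hence, $y\in X(K')$. This contradicts the hypothesis on $a$ and $b$, and proves the Claim.

We may assume that $L\equiv1\pmod n$. Since $b$ is a polynomial, we have $v(b)\ge-\gamma_0-D|v(\omega)|$ for some $\gamma_0\ge0$ and some integer $D\ge0$. Thus, $|v(b)|\le v(b)+2\gamma_0+2D|v(\omega)|$, and we get $\gamma'\ge0$ and an integer $L'\ge0$ with
\[
v(a)\le Lv(b)+\gamma'+L'|v(\omega)|\quad\mbox{ on }X.
\]
Take $\lambda=(c\,\omega^{L'})^n$, where $v(c)=-\gamma'$. All values of $\lambda$ lie in $P_n$, and $v(\lambda a)\le v(b^L)$ on $X$. By (\ref{select}), the polynomial $g=\langle\lambda a,b^L\rangle$ satisfies (a) and (b).
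\end{proof}

\section{Reduction of tuples of regular functions}\label{secSort}

In this section, $V$ is a variety of dimension at most $d$, where $d\ge1$. We fix $T\subseteq V(K)$ and $A=A(T)$. For $f=(f_1,\dots,f_m)\in A^m$, we write
\[
[f]=([f_1],\dots,[f_m]),\qquad \bb(f)=\{x\in T\mid f_1(x),\dots,f_m(x)\in P_n\}.
\]

\defn A tuple $g$ {\bf controls} a tuple $f$ if there is a step function $\ep$ such that, for $x\in T$, the value $[f(x)]$ depends only on $\ep(x)$ and $[g(x)]$.\medskip

This relation is transitive. We say that $f\in A^m$ is {\bf admissible} if $f_1,\dots,f_{m-1}$ are units. In this case, a {\bf monomial} in $f$ is an expression
\[
w=cf^\al=cf_1^{\al_1}\cdots f_m^{\al_m},\qquad c\in K^*,\quad \al\in\Z^m\setminus\{0\},\quad \al_m\ge0.
\]
It defines an element of $A$. We agree that $|v(0)|=\infty$. Zeros of $f_m$ are allowed only for the sake of Theorem \ref{sep}(b); everywhere else, $f_m$ will be a unit.

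\subsection{Sorting}

\begin{proposition}\label{sort}
Let $f\in A^m$ be admissible and let $W$ be a finite set of monomials in $f$. Then, there exist an admissible $g\in A^m$ and a positive integer $C$ such that
\begin{enumerate}
\item[(a)] $g_m$ and $f_m$ have the same zeros.
\item[(b)] $g$ controls $f$, and $\bb(g)=\bb(f)$.
\item[(c)] On $T$ we have $v(g_1)\ge0$, and $v(g_1)\le C(1+|v(w)|)$ for all $w\in W$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $w=cf^\al\in W$, and write $\al=k\al'$ with $k\ge1$ and $\al'$ primitive. Since $\g/\Z$ is divisible, there exists $c'\in P_n$ such that $0\le v(c)-kv(c')<kn$. The monomial $w'=c'f^{\al'}$ satisfies $|v(w')|\le|v(w)|+n$. Hence, after replacing each $w$ with $w'$ and enlarging $W$, we may assume that $W$ consists of monomials
\[
w_j=c_jf^{\al(j)},\qquad c_j\in P_n,\quad \al(j)\mbox{ primitive},\qquad 1\le j\le J,
\]
and that $f_1,\dots,f_m$ are among them.\medskip

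\noindent{\bf Step 1: removing ties.} Take $M=2J\rho+1$, and define
\[
s_j=\pi^{j\rho}w_j^M,\qquad u_j=\dfrac{s_j}{1+s_j^2}.
\]
For $x\in T$, let $J(x)=\{j\mid w_j(x)\ne0\}$. If $j\notin J(x)$, then $u_j(x)=0$. If $j\in J(x)$, then $v(s_j(x))\in j\rho+M\g$, so that $|v(s_j(x))|\ge\rho$. In particular, $1+s_j^2$ has no zeros and $u_j\in A$.

For $j\in J(x)$, let $\sigma_j=\pm1$ be the sign of $v(s_j(x))$. At $x$ we have $u_j\in s_j^{\sigma_j}(1+\pi^\rho\oo)$. Since $n\mid\rho$ and $M\equiv1\pmod n$, this gives
\begin{equation}\label{uj}
v(u_j)=|v(s_j)|\in\sigma_jj\rho+M\g,\qquad [u_j]=[f^{\sigma_j\al(j)}].
\end{equation}
For $j\ne k$, we have $1\le|\sigma_jj-\sigma_kk|\le2J-1$. Therefore,
\begin{equation}\label{gap}
|v(u_j(x))-v(u_k(x))|\ge\rho\quad\mbox{ for all distinct }j,k\in J(x).
\end{equation}

\noindent{\bf Step 2: the functions $g_i$.} Let $\ell$ be a prime divisor of $n$, and $n_\ell$ the largest power of $\ell$ dividing $n$. Say that $I\subseteq\{1,\dots,J\}$ is $\ell$-independent if the vectors $\al(j)$, $j\in I$, are linearly independent modulo $\ell$. For $1\le i\le m$, define
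\[
G_{\ell,i}=\sum_{\substack{I\ \ell\text{-independent}\\ \#I=i}}\ \prod_{j\in I}u_j,\qquad\quad g_i=\prod_{\ell\mid n}G_{\ell,i}^{\,n/n_\ell}.
\]

Fix $x\in T$. Let $r=m$ if $f_m(x)\ne0$, and $r=m-1$ otherwise. The vectors $\al(j)$, $j\in J(x)$, lie in $\Z^r\subseteq\Z^m$ and include its standard basis. If $r=m-1$, it follows that $g_m(x)=0$.

For each $\ell$, we run the greedy algorithm \cite{Ed} with weights $v(u_j(x))$. That is, for $t=1,\dots,r$, let $j_t\in J(x)$ be the index of least weight such that $\al(j_t)$ is not in the span of $\al(j_1),\dots,\al(j_{t-1})$ modulo $\ell$.

Let $I=\{k_1,\dots,k_i\}\subseteq J(x)$ be $\ell$-independent, listed by increasing weight. One of $\al(k_1),\dots,\al(k_t)$ lies outside the span of $\al(j_1),\dots,\al(j_{t-1})$ modulo $\ell$, so the weight of $k_t$ is at least that of $j_t$. By (\ref{gap}), if $I\ne\{j_1,\dots,j_i\}$, then the total weight of $I$ exceeds that of $\{j_1,\dots,j_i\}$ by at least $\rho$. By (\ref{negl}) and (\ref{uj}), at the point $x$ we get
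\[
[G_{\ell,i}]=[u_{j_1}\cdots u_{j_i}]=\left[f^{\sigma_{j_1}\al(j_1)+\cdots+\sigma_{j_i}\al(j_i)}\right],\qquad 1\le i\le r.
\]
These $r$ exponents are the rows of an $r\times r$ matrix $\Lambda_\ell$ which is invertible modulo $\ell$. Hence, $\Lambda=\sum_\ell(n/n_\ell)\Lambda_\ell$ is invertible modulo $n$. Viewing $K^*/P_n$ as a $\Z/n\Z$-module, we have at $x$:
\begin{equation}\label{matrix}
([g_i])_{i\le r}=\Lambda\cdot([f_i])_{i\le r},\qquad \Lambda\in\operatorname{GL}_r(\Z/n\Z).
\end{equation}
This shows that $g$ is admissible, that (a) holds, and that $\bb(g)=\bb(f)$.\medskip

\noindent{\bf Step 3: $g$ controls $f$.} The matrix $\Lambda$ depends only on $r$, the signs $\sigma_j$, and the order of the weights. The order of the weights of $j,k\in J(x)$ is given by the sign of the valuation of $s_j^{\sigma_j}s_k^{-\sigma_k}$, or of its inverse. In at least one of these two Laurent monomials, $f_m$ has a nonnegative exponent.

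Consider the $s_j$, together with all Laurent monomials $s_j^{\pm1}s_k^{\pm1}$ in which $f_m$ has a nonnegative exponent. They define elements of $A$. Let $\ep(x)$ record which of them have nonnegative valuation at $x$. Then, $\ep$ is a step function and $\Lambda$ is determined by $\ep(x)$ and $r$. Since $r$ is determined by $[g_m(x)]$, equation (\ref{matrix}) shows that $g$ controls $f$.\medskip

Finally, since all $\al(j)$ are primitive, we have $G_{\ell,1}=u_1+\cdots+u_J$. By (\ref{uj}) and (\ref{gap}), $v(G_{\ell,1})=\min_j|v(s_j)|$. As $|v(s_j)|\le J\rho+M|v(w_j)|$, we obtain (c).
\end{proof}

\subsection{Elimination of one function}
An algebraic relation allows us to trade one function for a simple set.

\begin{proposition}\label{drop}
Let $f\in A^m$ be admissible, with $m\ge2$. Suppose that $R(f)=0$ for some $R\in K[X_1,\dots,X_m]$ not divisible by $X_m$. Then, there exist an admissible $g\in A^{m-1}$ and a simple set $E$ such that $g$ controls $f$, the last entries of $f$ and $g$ have the same zeros, and $\bb(f)=E\cap\bb(g)$.
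\end{proposition}

\begin{proof}
Write $R=\sum_\al c_\al X^\al$ with all $c_\al\ne0$, and let
\begin{equation}\label{walls}
W=\left\{(c_\al/c_\be)f^{\al-\be}\mid \al\ne\be,\ \al_m\ge\be_m\right\}.
\end{equation}
Take $x\in T$. Some term of $R$ does not involve $X_m$, so the terms $c_\al f(x)^\al$ are not all zero. As their sum is zero, two nonzero terms have the same valuation. Hence, $v(w(x))=0$ for some $w\in W$.

Let $(g_1,\dots,g_m)$ and $C$ be given by Proposition \ref{sort}. Then, $0\le v(g_1)\le C$ on $T$. By Lemma \ref{step}(c), $[g_1]$ is a step function. We may take $g=(g_2,\dots,g_m)$ and $E=\{g_1\in P_n\}$.
\end{proof}

\subsection{Absorption of a simple set}
As long as $d$ functions remain, a simple set costs no extra condition.

\begin{proposition}\label{absorb}
Let $f\in(A^*)^m$ with $m\ge d$, and let $E$ be a simple set. Then, $E\cap\bb(f)=\bb(g)$ for some $g\in(A^*)^m$.
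\end{proposition}

\begin{proof}
By Lemma \ref{step}(a), there is $e\in A$ with $v(e)\ge1$ on $E$ and $v(1-e)\ge1$ outside $E$. The $m+1$ functions $f_1,\dots,f_m,e$ satisfy a nontrivial relation, which we write as
\[
\sum\nolimits_\al c_\al R_\al(e)f^\al=0,
\]
where $c_\al\in K^*$ and each $R_\al\in\oo[Y]$ is nonzero modulo $\pi$. Let $Q=\prod_\al R_\al$. By Hensel's lemma for coprime factorizations \cite[Theorem 4.1.3]{EP}, we have $Q=Q_0Q_1$ in $\oo[Y]$, where $Q_0$ is congruent to a power of $Y$ modulo $\pi$, and $Q_1(0)\in\oo^*$. The function $z=eQ_0(e)$ satisfies
\[
v(z)\ge1+v(Q(e))\ \mbox{ on }E,\qquad v(z)=0\ \mbox{ on }T\setminus E.
\]

Define $W$ as in (\ref{walls}), and let $(g_1,\dots,g_m)\in(A^*)^m$ and $C$ be given by Proposition \ref{sort}. We claim that
\begin{equation}\label{gz}
v(g_1)\le Cv(z)\quad\mbox{ on }E.
\end{equation}
This is clear at the points of $E$ where $Q(e)=0$, since $z$ vanishes there. At any other point of $E$, all terms of the relation are nonzero, and two of them have the same valuation. The corresponding $w\in W$ satisfies
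\[
|v(w)|=|v(R_\al(e))-v(R_\be(e))|\le v(Q(e))\le v(z)-1.
\]
Thus, (\ref{gz}) follows from Proposition \ref{sort}(c).

Take a multiple $L$ of $n$ with $L\ge C+3\rho$, and consider
\[
g_1'=\pi^{2\rho}g_1+\pi z^L.
\]
On $E$, we have $v(\pi z^L)\ge Cv(z)+3\rho\ge v(\pi^{2\rho}g_1)+\rho$, so that $[g'_1]=[g_1]$. Outside $E$, we have $v(\pi^{2\rho}g_1)\ge2\rho\ge v(\pi z^L)+\rho$, so that $[g_1']=[\pi]\ne[1]$. Hence, $g'_1$ is a unit and $\bb(g'_1,g_2,\dots,g_m)=E\cap\bb(f)$.
\end{proof}

Let $f$ be a tuple of $m$ units. If $m>d$, then $f$ satisfies a nonzero relation, from which we may cancel any power of $X_m$. Thus, Proposition \ref{drop} can be applied until $d$ units are left. The simple sets produced along the way are intersected, and then absorbed by Proposition \ref{absorb}. If $m<d$, we add entries equal to $1$. We have proved the following result.

\begin{theorem}\label{units}
Let $f$ be a finite tuple of units of $A$.
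\begin{enumerate}
\item[(a)] Some $g\in(A^*)^d$ controls $f$.
\item[(b)] For every simple set $E$, there exists $g\in(A^*)^d$ with $\bb(g)=E\cap\bb(f)$.
\end{enumerate}
\end{theorem}

\section{Basic sets}\label{secBasic}

Let $V$ be a variety of dimension at most $d$, where $d\ge1$.

\subsection{Basic open sets}
Given $f_1,\dots,f_m\in K[V]$, take $h=f_1\cdots f_m$ and $T=\{h\ne0\}$. The $f_i$ are units of $A(T)$. Applying Theorem \ref{units}(b) with $E=T$, and clearing denominators by (\ref{clear}) with $N=n$, we obtain our first main theorem.

\begin{theorem}\label{open}
For all $f_1,\dots,f_m\in K[V]$, there exist $g_1,\dots,g_d\in K[V]$ such that, in $V(K)$,
\[
\{f_1,\dots,f_m\in P_n\}=\{g_1,\dots,g_d\in P_n\}.
\]
Moreover, each $g_i$ has the same zeros in $V(K)$ as $f_1\cdots f_m$.
\end{theorem}

\noindent{\bf Remark.} The characteristic of $K$ entered this proof only through the existence of $\rho$. Thus, Theorem \ref{open} holds over local fields of characteristic $p$ too, provided that $p\nmid n$.

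\subsection{Basic closed sets}
We pass from open to closed sets by induction on the dimension, following the pattern of the real case \cite{Br91,Sch}.

\begin{theorem}\label{closed}
Every set $B=\{f_1,\dots,f_m\in\pb\}\subseteq V(K)$ can be written as $\{g_1,\dots,g_s\in\pb\}$, with $g_i\in K[V]$ and $s=\binom{d+1}2$.
\end{theorem}

\begin{proof}
Let $f'_i$ be given by Lemma \ref{generic}. The subvariety $Z$ defined by $h=f'_1\cdots f'_m$ has dimension less than $d$, and $B\setminus Z(K)=\{f'_1,\dots,f'_m\in P_n\}$. By Theorem \ref{open}, there are $g_1,\dots,g_d$, each one with zero set $Z(K)$, such that
\begin{equation}\label{BZ}
\{g_1,\dots,g_d\in P_n\}=B\setminus Z(K),\qquad\{g_1,\dots,g_d\in\pb\}=B\cup Z(K).
\end{equation}

Suppose $d=1$. Then $Z(K)$ is finite, and we may choose $b_0\in K[V]$ equal to $0$ on $Z(K)\cap B$ and equal to $1$ on $Z(K)\setminus B$. Let $g$ be given by Lemma \ref{patch} for $X=B$, $a=g_1$ and $b=\pi b_0^n$. On $B$ we have $[g]=[g_1]$, so that $g\in\pb$. At a point outside $B$, the values of $g_1$ and $b$ are not both zero, and neither lies in $P_n$; hence, $g\notin\pb$. Thus, $B=\{g\in\pb\}$.

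Suppose $d>1$. By induction, there are $b_j\in K[V]$, for $1\le j\le\binom d2$, such that $B\cap Z(K)$ is defined in $Z(K)$ by the conditions $b_j\in\pb$. On the set $X_j=B\cap\{b_j\notin P_n\}$, every zero of $h$ is a zero of $b_j$. Let $b'_j$ be given by Lemma \ref{patch} for $X=X_j$, $a=h^n$ and $b=b_j$.

On $Z(K)$ we have $[b'_j]=[b_j]$. On $X_j$ we have $[b'_j]=[h^n]$, while on $B\setminus X_j$ both $h^n$ and $b_j$ lie in $\pb$. Hence, $b'_j\in\pb$ on the whole of $B$. By (\ref{BZ}), the $d+\binom d2$ conditions $g_i\in\pb$, $b'_j\in\pb$ define $B$.
\end{proof}

\subsection{Optimality}
Order the monomials in $t_1,\dots,t_k$ lexicographically, comparing first the exponents of $t_k$, then those of $t_{k-1}$, and so on. The {\bf initial term} of a nonzero $g\in K[t_1,\dots,t_k]$ is its least term $ct^\al$, and $\al$ is its {\bf initial exponent}. If $g(t_1,\dots,t_{k-1},0)$ is a nonzero polynomial, then it has the same initial term as $g$.

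The next lemma provides finite sets of test points. They play the role of the fans of real algebraic geometry \cite{ABR}. Products of vectors are taken coordinatewise.

\begin{lemma}\label{test}
Consider an exponent $N$, a finite set $\Theta\subseteq K^*$ and finitely many nonzero polynomials $g_j\in K[t_1,\dots,t_k]$, with initial terms $c_jt^{\al(j)}$. Then, there exists $\tau\in (P_N)^k$ such that $0<v(\tau_1)<\cdots<v(\tau_k)$ and
\[
[g_j(\theta\tau)]_N=[c_j\theta^{\al(j)}]_N\quad\mbox{ for all }j\mbox{ and all }\theta\in\Theta^k.
\]
\end{lemma}

\begin{proof}
Take an integer $b\ge2$ larger than all exponents occurring in the $g_j$. Then, $\al(j)$ is the only exponent of $g_j$ that minimizes $\sum_i\al_ib^i$. Take $\tau_i=y^{Nb^i}$ with $y\in K^*$. If $v(y)$ is large enough, the initial terms dominate, and (F1) applies.
\end{proof}

The closed set below is modelled on the real examples of Scheiderer \cite{Sch}.

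\begin{theorem}\label{sharpBasic}
For $V=\mathbb A^d$, the bounds in Theorems \ref{open} and \ref{closed} are optimal.
\end{theorem}

\begin{proof}
We apply Lemma \ref{test} with $N=n$ and $\Theta=\{1,\pi,\dots,\pi^{n-1}\}$. We identify $\theta\in\Theta^k$ with the vector $y\in(\Z/n\Z)^k$ of its valuations. Then, $\theta\tau\in (P_n)^k$ if and only if $y=0$. Also, if $g_j(\tau)\in P_n$, then
\begin{equation}\label{linear}
g_j(\theta\tau)\in P_n\ \Longleftrightarrow\ \al(j)\cdot y=0\ \mbox{ in }\Z/n\Z.
\end{equation}

Suppose that $(P_n)^d=\{g_1,\dots,g_s\in P_n\}$. By (\ref{linear}), the initial exponents define an injective homomorphism $(\Z/n\Z)^d\to(\Z/n\Z)^s$. Hence, $s\ge d$.

Now, let $a_k=\pi^{-k\rho}$, and let $B\subseteq K^d$ be defined by the following conditions, for $k=1,\dots,d$:
\[
(\ast)_k\qquad\quad x_k\in\pb,\qquad x_k^n(x_i-a_k)\in\pb\ \mbox{ for all }i<k.
\]
Let $Z_k=\{x_{k+1}=\cdots=x_d=0\}$, for $0\le k\le d$. Fix $k\ge1$, and parametrize $Z_k$ by
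\[
\psi(t)=(a_k+t_1,\dots,a_k+t_{k-1},t_k,0,\dots,0).
\]
Take $t\in\oo^k$. The point $\psi(t)$ satisfies $(\ast)_l$ for $l>k$, because $x_l=0$. It satisfies $(\ast)_l$ for $l<k$, because $x_l$ and all $x_i-a_l$ with $i<l$ lie in $a_k(1+\pi^\rho\oo)\subseteq P_n$. Therefore,
\[
\psi(t)\in B\ \Longleftrightarrow\ t_k=0\ \mbox{ or }\ t_1,\dots,t_k\in\pb.
\]

Suppose that $B=\{g_1,\dots,g_s\in\pb\}$. Apply Lemma \ref{test} to the nonzero polynomials among the $g_j\circ\psi$ and their restrictions to $t_k=0$. Note that $\psi(\theta\tau)\in B$ if and only if $y=0$.

If $g_j$ vanishes on $Z_k$, it imposes no condition on $y$. If $g_j$ does not vanish on $Z_{k-1}$, then $[g_j(\psi(\theta\tau))]$ is unchanged when the last coordinate of $\theta\tau$ is replaced with $0$. The resulting point lies in $B$, so this $g_j$ imposes no condition on $y$ either. By (\ref{linear}), each remaining $g_j$ imposes one linear condition. Hence, at least $k$ of the $g_j$ vanish on $Z_{k-1}$ but not on $Z_k$. Summing over $k$, we get $s\ge\binom{d+1}2$.
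\end{proof}

\section{Separating families}\label{secSep}

\subsection{Upper bounds}
If the exponent is allowed to grow, a step function can be stored in the valuation of a unit.

\begin{lemma}\label{code}
Let $g$ be a unit of $A(T)$ and $\ep$ a step function on $T$. Then, there exist a unit $g'$ and a multiple $N$ of $n$ such that $[g'(x)]_N$ determines both $[g(x)]_n$ and $\ep(x)$.
\end{lemma}

\begin{proof}
We may assume that $\ep$ takes values in $\{0,\dots,M-1\}$, with $M\equiv1\pmod n$. Let $N=nM$. By Lemma \ref{step}(b), there is a unit $u$ with $[u]_N=[\pi^{n\ep}]_N$. Take $g'=ug^M$. Then, $[g']_n=[g]_n$ and $v(g')\in n\ep+M\g$. The latter coset determines $\ep$, because $n$ is prime to $M$.
\end{proof}

\begin{theorem}\label{sep}
\begin{enumerate}
\item[(a)] If $\dim V\le d$, then every semialgebraic subset of $V(K)$ has a separating family with $\binom{d+1}2+1$ elements.
\item[(b)] For $d\ge1$, every semialgebraic subset of $K^d$ has a separating family with $\binom d2+2$ elements.
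\end{enumerate}
\end{theorem}

\begin{proof}
Let $f=(f_1,\dots,f_m)$ be separating for $S$, with exponent $n$.\medskip

\noindent{\bf Proof of (a).} If $d=0$, then $V(K)$ is finite, and we take a polynomial equal to $0$ on $S$ and to $1$ outside $S$. Suppose $d\ge1$. Let $f'_i$ be given by Lemma \ref{generic}, let $Z$ be the subvariety defined by $h=f'_1\cdots f'_m$, and let $T=\{h\ne0\}$. On $T$, the function $f_i/f'_i$ takes only the values $0$ and $1$, so that $\{f_i=0\}=\{v(f_i/(\pi f'_i))\ge0\}$ is simple. Hence, $f'$ controls $f$.

By Theorem \ref{units}(a) and Lemma \ref{code}, there are units $g_1,\dots,g_d$ whose classes modulo some $P_N$ determine $[f]$ on $T$. Consider the polynomials $\tilde g_1,\dots,\tilde g_d$ of (\ref{clear}). The class of $\tilde g_1(x)$ tells whether $x\in T$. If so, the classes of the $\tilde g_i(x)$ tell whether $x\in S$. By induction, $S\cap Z(K)$ has a separating family in $Z$ with $\binom d2+1$ elements. We lift it to $K[V]$, add $\tilde g_1,\dots,\tilde g_d$, and take a common multiple of the exponents.\medskip

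\noindent{\bf Proof of (b).} For $d=1$ this follows from (a), so suppose $d\ge2$. We may assume that $m\ge1$ and that the $f_i$ are irreducible and pairwise non-proportional. Let $Y$ be the union of the subvarieties $\{f_i=f_j=0\}$, for $i\ne j$. Then, $\dim Y\le d-2$. Define
\[
F=f_1\cdots f_m,\qquad F_i=F/f_i,\qquad u_i=\langle f_i,F_i\rangle,\qquad h=u_1\cdots u_m.
\]
The set $T=\{h\ne0\}$ is the complement of $Y(K)$, and the $u_i$ are units of $A(T)$.

The subset $E_i=\{v(f_i)\le v(F_i)\}$ of $T$ is simple, because $f_i^{2\rho+1}/u_i$ has valuation $0$ on $E_i$ and valuation at least $1$ outside $E_i$. By (\ref{select}), we have $[f_i]=[u_i]$ on $E_i$, and $[f_i]=[F/u_i]$ on $T\setminus E_i$. Thus, the admissible tuple $(u_1,\dots,u_m,F)$ controls $f$. If its length is less than $d$, we insert entries equal to $1$ at the beginning.

Since $T$ is Zariski dense, $A(T)$ is a subring of $K(x_1,\dots,x_d)$. Hence, a tuple of length greater than $d$ whose last entry is nonzero satisfies a relation not divisible by the last variable. Proposition \ref{drop} preserves the zeros of the last entry, so we may apply it repeatedly. We get an admissible $g\in A(T)^d$ which controls $f$.

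As $d\ge2$, the entry $g_1$ is a unit. By Lemma \ref{code} and (\ref{clear}), we obtain $d$ polynomials whose classes tell whether $x\in T$ and, if so, whether $x\in S$. By (a), the set $S\cap Y(K)$ requires at most $\binom{d-1}2+1$ further polynomials. The total is $d+\binom{d-1}2+1=\binom d2+2$.
\end{proof}

\subsection{Optimality}
We construct a flag of varieties, each one folded along the previous one. Fix $D\ge1$, and consider $K^{D+1}$ with coordinates $x_0,\dots,x_D$ and standard basis $e_0,\dots,e_D$. Define polynomial maps $\varphi_k\colon K^k\to K^{D+1}$, for $0\le k\le D$, by $\varphi_0=0$ and
\[
\varphi_k(t_1,\dots,t_k)=\varphi_{k-1}(t_1^2,\dots,t_{k-1}^2)+t_ke_k+t_k(t_1+\cdots+t_{k-1})e_0.
\]
The point $\varphi_k(t)$ has $x_i=t_i^{2^{k-i}}$ for $1\le i\le k$, and $x_i=0$ for $i>k$. The Zariski closure $Z_k$ of the image of $\varphi_k$ is irreducible of dimension $k$. Since
\begin{equation}\label{fold}
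\varphi_k(t_1,\dots,t_{k-1},0)=\varphi_{k-1}(t_1^2,\dots,t_{k-1}^2),
\end{equation}
we have $\{0\}=Z_0\subset Z_1\subset\cdots\subset Z_D$.

Let $F=0$ be an equation of the hypersurface $Z_D$, and choose $z\in K^{D+1}$ with $F(z)F(-z)\ne0$. By (F1), there is a group $H=P_{N_0}$ such that $-1\notin H$. It contains no nontrivial root of unity whose order is a power of $2$. Define
\[
S_0=\bigcup_{k=1}^D\varphi_k(H^k),\qquad S=S_0\cup(z+S_0)\cup\{z\},\qquad V_D=Z_D\cup(z+Z_D),
\]
where $H^k$ is a cartesian power. By (F2), $S$ is a semialgebraic subset of $V_D(K)$. Note that $z\in S$ and $0\notin S$.

\begin{lemma}\label{flag}
Suppose that $g_1,\dots,g_s\in K[x_0,\dots,x_D]$ restrict to a separating family for $S$ in $V_D$. Then, for $1\le k\le D$, at least $k$ of the $g_j$ vanish on $Z_{k-1}$ but not on $Z_k$. The same holds for $z+Z_{k-1}$ and $z+Z_k$.
\end{lemma}

\begin{proof}
We may assume that the exponent $N$ of the family is a multiple of $N_0$. For each $g_j$ not vanishing on $Z_k$, let $\al(j)$ be the initial exponent of $g_j\circ\varphi_k$. If $g_j$ does not vanish on $Z_{k-1}$, then (\ref{fold}) shows that $\al(j)\in2\Z^k$.

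Suppose that the first statement fails. Then, the $\al(j)$ do not span $(\Z/2\Z)^k$. Hence, there exists $\theta\in\{\pm1\}^k$, different from $(1,\dots,1)$, such that $\theta^{\al(j)}=1$ for all $j$. Apply Lemma \ref{test} with $\Theta=\{\pm1\}$ to the nonzero $g_j\circ\varphi_k$ and to $F(\varphi_k-z)$, which is nonzero because $F(-z)\ne0$. We get $\tau\in H^k$ such that $\varphi_k(\theta\tau)\notin z+Z_D$, and all $g_j$ have the same class at $\varphi_k(\tau)$ and at $\varphi_k(\theta\tau)$.

Since $\varphi_k(\tau)\in S$, we deduce that $\varphi_k(\theta\tau)\in S$, and so $\varphi_k(\theta\tau)\in S_0$. The last nonzero coordinate of this point is $x_k$. Hence, $\varphi_k(\theta\tau)=\varphi_k(t)$ for some $t\in H^k$. Comparing the coordinates $x_1,\dots,x_k$, we see that each $t_i/\tau_i\in H$ is a root of unity whose order is a power of $2$. Thus, $t=\tau$. The coordinate $x_k$ now gives $\theta_k=1$, and the coordinate $x_0$ gives
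\[
(\theta_1-1)\tau_1+\cdots+(\theta_{k-1}-1)\tau_{k-1}=0.
\]
As the $\tau_i$ have distinct valuations, all $\theta_i$ are equal to $1$. This is a contradiction.

The second statement is proved in the same way, using $F(\varphi_k+z)$ and the fact that $z+\varphi_k(\theta\tau)\ne z$.
\end{proof}

\begin{theorem}\label{sharpSep}
For every $d\ge1$, both bounds in Theorem \ref{sep} are optimal.
\end{theorem}

\begin{proof}
Take $D=d$, and a separating family for $S$ in $V_d$. By Lemma \ref{flag}, at least $\binom{d+1}2$ of its members vanish at $0$, and at least as many vanish at $z$. If the family had only $\binom{d+1}2$ members, they would all vanish at both points. This is impossible, because $z\in S$ and $0\notin S$. Thus, the bound in (a) is attained.

For (b), suppose first that $d\ge2$. Take $D=d-1$, and a family of nonzero polynomials which is separating for $S$ in $K^d$. Some member must vanish on $Z_D$. Otherwise, Lemma \ref{test} gives a point of $\varphi_D(H^D)\subseteq S$ where no member vanishes. All classes are constant near this point, so $S$ contains a ball, whereas $S$ lies in a hypersurface. Similarly, some member vanishes on $z+Z_D$. Together with Lemma \ref{flag}, this gives $\binom d2+1$ members vanishing at $0$, and as many vanishing at $z$. As before, the family needs at least one more member.

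For $d=1$, take $S=\{x(x-1)\in P_2\}\cup\{1\}$. Both $0$ and $1$ are boundary points of $S$, so a single separating polynomial would vanish at both. But $1\in S$ and $0\notin S$.
\end{proof}

\section{Comparison with real closed fields}\label{secReal}

Separating families over a real closed field are defined in the same way, with signs in place of classes. Marshall studied their minimal size in \cite{Mar}. For the sake of comparison, and with no claim of novelty, let us see why at least $2^{d-1}$ polynomials may be needed in $\R^d$.

Choose pairwise disjoint open intervals $I_\Sigma\subseteq\R$, indexed by the subsets $\Sigma\subseteq\{\pm1\}^{d-1}$, and consider
\[
S=\bigcup\nolimits_\Sigma\,I_\Sigma\times\{y\in\R^{d-1}\mid\operatorname{sign}(y)\in\Sigma\}.
\]
Let $g_1,\dots,g_s\in\R[t,y]$ be a separating family of nonzero polynomials, with initial terms $c_j(t)y^{\al(j)}$ with respect to $y$. Choose $t_\Sigma\in I_\Sigma$ where no $c_j$ vanishes. With test points as in Lemma \ref{test}, we see that the signs of $c_1(t_\Sigma),\dots,c_s(t_\Sigma)$ determine $\Sigma$. Hence, $2^s\ge2^{2^{d-1}}$.

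This argument breaks down over $K$, because the groups $K^*/P_N$ have unbounded order. Lemma \ref{code} exploits precisely this fact. If we keep the exponent fixed, we still get a bound, which is analogous to Br\"ocker's bound for the number of basic sets in a union \cite{Br91}. We do not claim that it is optimal.

\begin{theorem}\label{union}
Suppose that $\dim V\le d$, and that $S\subseteq V(K)$ has a separating family with exponent $n$. Let $q$ be the order of $K^*/P_n$. Then, $S$ is a disjoint union of at most $1+q+\cdots+q^d$ sets of the form
\[
\{g_0=0,\ g_1,\dots,g_d\in P_n\},\qquad g_0,\dots,g_d\in K[V].
\]
\end{theorem}

\begin{proof}
If $d=0$, then $S$ is finite, so it is the zero set of one polynomial. For $d\ge1$, take $Z$ and $T$ as in the proof of Theorem \ref{sep}(a). By Theorem \ref{units}(a), there are $u\in(A(T)^*)^d$ and a step function $\ep$ such that, for $x\in T$, the pair $(\ep(x),[u(x)])$ tells whether $x\in S$.

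Let $c$ run over a system of representatives of $(K^*/P_n)^d$. The $q^d$ sets $\bb(c^{-1}u)$ form a partition of $T$. Moreover,
\[
S\cap\bb(c^{-1}u)=E_c\cap\bb(c^{-1}u),
\]
where $E_c$ is a union of fibres of $\ep$. By Theorem \ref{units}(b) and (\ref{clear}), each of these sets has the required form, with $g_0=0$. We conclude by applying the induction hypothesis to $S\cap Z(K)$, and merging each equation with the equation of $Z$ by means of the form $\langle\,,\rangle$.
\end{proof}

\end{document}
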